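\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\vin}{\mathrm{in}}
\newcommand{\vout}{\mathrm{out}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{Stably Simple Nil Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a simple nil algebra over every field (\ref{thm:simple}). For countable fields this is a theorem of Smoktunowicz, who asked whether uncountable fields are also possible. We show further that the algebra can be chosen to stay both simple and nil under every extension of scalars (\ref{thm:stable}). Adjoining an identity gives a stably just infinite algebra whose Jacobson radical is nonzero, nil and idempotent (\ref{cor:sji}). The proofs rest on a rank estimate for sums over paths in certain quiver representations (\ref{prop:small}).
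\end{abstract}

\maketitle

\section{Introduction}

A ring $S$, not assumed to have an identity, is \emph{simple} if $S^2\neq 0$ and its only ideals are $0$ and $S$. Adjoining an identity to an infinite dimensional simple nil algebra would produce an algebra with a single nontrivial ideal, of codimension one. Such an algebra belongs to a class studied by Bell, Farina and Pendergrass-Rice \cite{BFP}, whose terminology we recall.

\begin{definition}
An infinite dimensional unital $k$-algebra $A$ is \emph{just infinite} if $A/I$ is finite dimensional for every ideal $I\ne 0$. It is \emph{stably just infinite} if the $K$-algebra $A\otimes_kK$ is just infinite for all fields $K\supseteq k$.
\end{definition}

By a theorem of Farkas and Small \cite{FS}, an affine just infinite algebra over an uncountable field is primitive or PI unless its Jacobson radical $J$ is nonzero. The stable version was introduced in \cite{BFP} with a view to comparing small and large ground fields. When $J\neq 0$, either the powers of $J$ intersect in zero or one of them is a simple ring (Proposition \ref{prop:dichotomy}). For a countably generated algebra over an uncountable field, $J$ is nil \cite{Am}. To decide whether the second alternative occurs there, one must therefore decide whether simple nil algebras exist over such fields.

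The existence of simple nil rings is a classical problem, associated with Levitzki, Jacobson and Kaplansky. S\c{a}siada found a simple Jacobson radical ring \cite{SC}, and Smoktunowicz \cite{Sm2} constructed a simple nil algebra over each countable field. She posed the uncountable case in her address to the International Congress \cite{Sm3}, and to our knowledge it has remained open.

Nilness is a much stronger condition over an uncountable field. There it forces a bound on the index of nilpotence in each finite dimensional subspace, and it passes to matrix rings and polynomial rings \cite{Am}. Over countable fields it passes neither to polynomial rings \cite{Sm1} nor, by the recent counterexample to K\"othe's conjecture (see \cite{NR}), to matrix rings. The property to aim for is thus the following one.

\begin{definition}
A $k$-algebra $R$ is \emph{stably nil} if $M_n(R\otimes_kC)$ is nil for every $n\geq 1$ and every commutative unital $k$-algebra $C$.
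\end{definition}

Our first theorem answers Smoktunowicz's question. Its proof does not use \cite{Sm2}.

\begin{theorem}\label{thm:simple}
Let $k$ be any field. There is a stably nil $k$-algebra generated by elements $x,a_1,\dots,a_{32},c_1,\dots,c_{32}$ such that
\[
x=\sum_{i=1}^{32}a_ix^2c_i\neq 0 .
\]
Consequently there is a simple nil algebra over $k$.
\end{theorem}

Simplicity can be lost when scalars are extended. The second theorem shows that this too can be prevented, so that one example serves for all fields of a given characteristic.

\begin{theorem}\label{thm:stable}
Let $k$ be any field. There is a stably nil $k$-algebra $S$ of countable dimension such that $S\otimes_kK$ is a simple ring for every field $K\supseteq k$.
\end{theorem}

\begin{corollary}\label{cor:sji}
Over every field there is a countably generated stably just infinite algebra whose Jacobson radical is a simple nil ring of codimension one.
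\end{corollary}

Here is the idea. Repeated substitution of $\sum a_ix^2c_i$ for $x$ produces a binary tree. We model the first $n$ substitutions by a finite dimensional module in which every node of the tree has its own tensor factor. To impose nilness we must kill the coefficients of high powers of generic elements, and in degree $d$ the number of these is polynomial in $d$. The main point is that the corresponding operators split into pieces whose relative rank decays exponentially with the degree. All of them can therefore be killed by discarding at most half of the space at each node.

Several ingredients come from earlier work. The use of a relation of this shape to obtain a simple ring is due to S\c{a}siada \cite{SC}, who used $x=yx^2y$. The polynomial count of coefficients is the one in Golod's construction of nil algebras \cite{Go}. Measuring constraints in a tensor product by their relative dimension was suggested by the quantum Lov\'asz local lemma \cite{AKS}, although that lemma is not used.

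Section \ref{sec:nil} collects some ring-theoretic preliminaries. The modules, which we call networks, are defined in \S\ref{sec:networks}. The rank estimate is proved in \S\ref{sec:rank} and used to force nilness in \S\ref{sec:sealed}. Theorem \ref{thm:simple} is proved in \S\ref{sec:simple}, and Theorem \ref{thm:stable} and its corollary in \S\ref{sec:scalars}.

Algebras are associative and need not have an identity. Ideals of an algebra are understood to be subspaces, and unadorned tensor products are over $k$.

\section{Stably Nil Algebras}\label{sec:nil}

In this section we record criteria for simplicity and for stable nilness. The first is well known.

\begin{lemma}\label{lem:heart}
Let $S=S^2\neq 0$ be an ideal of an algebra $R$ which is contained in every nonzero ideal of $R$. Then $S$ is a simple ring.
\end{lemma}

\noindent{\bf Proof.}
The ideal $\{r\in R\mid SrS=0\}$ does not contain $S$, so it is zero. If $I$ is a nonzero ideal of the ring $S$, then $SIS$ is therefore a nonzero ideal of $R$, and $S\subseteq SIS\subseteq I$.
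\qed

\begin{proposition}\label{prop:dichotomy}
Let $A$ be just infinite with Jacobson radical $J$. Then either $\bigcap_nJ^n=0$ or some power of $J$ is a simple ring.
\end{proposition}

\noindent{\bf Proof.}
If $S=\bigcap_nJ^n$ is nonzero, it has finite codimension, so $S=J^n=S^2$ for large $n$. The image of $J$ in a finite dimensional quotient of $A$ is nilpotent, so every nonzero ideal contains $S$. Now apply Lemma \ref{lem:heart}.
\qed

\medskip
Throughout the paper $F=k\langle y_1,y_2,\dots\rangle$ is the free unital algebra on countably many \emph{letters}, $F_+$ is the ideal they generate, and $x=y_1$. For $s\geq1$ let $A_1,\dots,A_s$ be generic $s\times s$ matrices. Their entries form a set $\xi$ of $s^3$ central indeterminates. Put
\[
v_s=A_1y_1+\dots+A_sy_s\in M_s(F[\xi]).
\]

\begin{lemma}\label{lem:generic}
Let $N_1,N_2,\dots$ be positive integers, and let $\cN$ be the ideal of $F$ generated by the coefficients, with respect to $\xi$, of the entries of all the matrices $v_s^{N_s}$. Then $R=F_+/\cN$ is stably nil.
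\end{lemma}

\noindent{\bf Proof.}
Let $C$ be a commutative unital algebra and $t$ an indeterminate. Any square matrix $L$ whose entries are $C[t]$-linear combinations of letters is, after padding with zeros, a specialization of some $v_s$. It is therefore nilpotent modulo $\cN$.

Let $u$ be a square matrix over $F_+\otimes C$. We linearize $1-tu$ by Higman's trick \cite{Hi}, which rests on the identity
\[
\begin{pmatrix}1&g\\0&1\end{pmatrix}
\begin{pmatrix}f&-g\\h&1\end{pmatrix}
\begin{pmatrix}1&0\\-h&1\end{pmatrix}
=\begin{pmatrix}f+gh&0\\0&1\end{pmatrix}.
\]
At the cost of one new row and column, a term $gh$ in an entry is replaced by its two factors, which we take to have positive degree in the letters. After finitely many steps, the direct sum of $1-tu$ and an identity matrix has been transformed by elementary operations into $1-L$, with $L$ as above. Hence $1-tu$ is invertible over $((F/\cN)\otimes C)[t]$. Its inverse must be $\sum_jt^ju^j$, so $u$ is nilpotent modulo $\cN$.
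\qed

\medskip
Subalgebras, quotients and scalar extensions of stably nil algebras are stably nil. Our task is to find a sequence $(N_s)$ for which $F/\cN$ has enough modules.

\section{Networks}\label{sec:networks}

By a \emph{diagram} we mean a finite quiver without oriented cycles, together with a finite dimensional space $V(p)$ at each vertex $p$ and, for each arrow $e\colon p\to q$, a linear map $\varphi_e\colon V(p)\to V(q)$ and a letter, called the \emph{label} of $e$. Parallel arrows are allowed. The space $\bigoplus_pV(p)$ is a left $F$-module, on which a letter acts as the sum of the maps $\varphi_e$ with that label. A diagram can be tensored with a vector space $E$ by replacing $V(p)$ with $V(p)\otimes E$ and $\varphi_e$ with $\varphi_e\otimes 1$.

Suppose that a diagram $\Delta$ has two distinguished vertices $\vin$ and $\vout$, with $V(\vin)=V(\vout)=H$. Its \emph{double} $\Delta^{(2)}$ is obtained from the two diagrams $\Delta\otimes H$ and $H\otimes\Delta$ by identifying $\vout$ of the first with $\vin$ of the second. We call these the first and second \emph{copies} of $\Delta$. The three distinguished vertices of the double are called \emph{left}, \emph{middle} and \emph{right}, and each carries $H\otimes H$. It is essential that the two copies act on different tensor factors.

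\begin{definition}\label{def:network}
\emph{Networks} are the diagrams built by the following recursion. Take vertices $\vin$ and $\vout$, both carrying a space $H\neq0$, and an arrow $\vin\to\vout$ labelled $x$ which carries the identity map. Then attach a finite, possibly empty, set of disjoint \emph{branches}. A branch $\beta$ consists of
\begin{enumerate}
\item a diagram $\Delta_\beta^{(2)}\otimes E_\beta$, where $\Delta_\beta$ is a network already built and $E_\beta$ is a nonzero finite dimensional space;
\item finitely many \emph{entrances}, which are arrows from $\vin$ to its left vertex, and finitely many \emph{exits}, which are arrows from its right vertex to $\vout$.
\end{enumerate}
Entrances and exits carry arbitrary linear maps and have labels other than $x$. Writing $H=H(\Gamma)$ for the resulting network $\Gamma$, we put
\[
U_\beta=H(\Delta_\beta)\otimes H(\Delta_\beta)\otimes E_\beta,\qquad
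w_\beta=\frac{\dim U_\beta}{\dim H(\Gamma)},
\]
and we require that $\sum_\beta w_\beta\leq 1/16$.
\end{definition}

The vertices $\vin$ and $\vout$ of $\Gamma$ have \emph{depth} $0$, and a vertex of depth $j$ in either copy of $\Delta_\beta$ has depth $j+1$ in $\Gamma$. An arrow changes the depth by at most one.

The \emph{cells} of $\Gamma$ are the copies of the $\Delta_\beta$ and, recursively, their cells. Each cell is a network tensored with a vector space. A path can enter a cell only through the vertex $\vin$ of that cell and can leave it only through $\vout$. A path between two vertices of a cell stays in the cell.

\begin{lemma}\label{lem:basic}
Let $\Gamma$ be a network and $j\geq0$.
\begin{enumerate}
\item A path all of whose vertices have depth at most $j$ has length at most $3\cdot2^j-2$.
\item The sum of $\dim V(p)$ over the vertices $p$ of depth $j$ is at most $2\cdot 8^{-j}\dim H(\Gamma)$.
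\end{enumerate}
\end{lemma}

\noindent{\bf Proof.}
Both statements are clear for $j=0$, and we use induction. A path which meets a branch consists of at most one entrance, a path in each of the two copies, and at most one exit. Since $2(3\cdot2^j-2)+2=3\cdot 2^{j+1}-2$, this gives (1). The vertices of depth $j+1$ in a branch $\beta$ carry total dimension at most $2\cdot2\cdot8^{-j}\dim U_\beta$. Summing over $\beta$ gives (2).
\qed

\section{Rank Estimates}\label{sec:rank}

In this section we show that paths from deep vertices, weighted by generic matrices, reach only a small subspace of $H(\Gamma)$. The integer $s$ is fixed throughout the section.

The \emph{weight} of an arrow $e$ labelled $y_i$ is $A_i\otimes\varphi_e$, where $A_i=0$ for $i>s$. The weight of a path is the composite of the weights of its arrows, and a path of length zero has weight $1$. If $\cP$ is a set of paths from $p$ to $q$, let $[\cP]$ be the sum of their weights. This is an $s\times s$ matrix of polynomials in $\xi$ with coefficients in $\Hom(V(p),V(q))$, and we call these linear maps the \emph{coefficients} of $[\cP]$.

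We write $G_s(p,q)$ for $[\cP]$ when $\cP$ consists of all paths from $p$ to $q$. The part of $G_s(p,q)$ of degree $n$ in $\xi$ is the component of the action of $v_s^n$ going from $V(p)$ to $V(q)$.

Let $\bar k$ be an algebraic closure of $k$. Substituting elements of $\bar k$ for $\xi$ turns $[\cP]$ into a $\bar k$-linear map $\bar k^s\otimes V(p)\to\bar k^s\otimes V(q)$, which we call a \emph{value} of $[\cP]$. The \emph{support} of a value $T$ is the sum of the images of its $s^2$ entries. It is also the sum of the $s$ coordinate projections of the image of $T$, so
\begin{equation}\label{eq:support}
\dim(\text{support of }T)\leq s\rank T .
\end{equation}
If $\cP$ is a set of paths in a network $\Gamma$ from a fixed vertex to $\vout$, we put
\[
\rho(\cP)=\frac{s^3\,\max_T\rank T}{\dim H(\Gamma)},
\]
where $T$ runs through the values of $[\cP]$. Note that $\rho(\cP)\le s^4$.

Let $\beta$ be a branch of $\Gamma$. Let $\cP$ be a set of paths in $\Delta_\beta$ from a fixed vertex to $\vout$, and let $\cQ$ be a set of paths in $\Delta_\beta$ from $\vin$ to $\vout$. We form two sets of paths in $\Gamma$:
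\begin{itemize}
\item $\cP^\beta$ consists of a member of $\cP$ in the second copy, followed by any exit of $\beta$;
\item $(\cP,\cQ)^\beta$ consists of a member of $\cP$ in the first copy, followed by a member of $\cQ$ in the second copy and any exit of $\beta$.
\end{itemize}

\begin{lemma}\label{lem:product}
We have $\rho(\cP^\beta)\leq w_\beta\,\rho(\cP)$ and
\[
\rho\big((\cP,\cQ)^\beta\big)\leq w_\beta\min\{\rho(\cP),\ \rho(\cQ),\ \rho(\cP)\rho(\cQ)\}.
\]
\end{lemma}

\noindent{\bf Proof.}
Let $T$ and $T'$ be the values of $[\cP]$ and $[\cQ]$ at the same point. In either copy of $\Delta_\beta$, the operator $T$ is tensored with the identity of $H(\Delta_\beta)\otimes E_\beta$. This multiplies its rank by $\dim U_\beta/\dim H(\Delta_\beta)$, and the same holds for $T'$. Composition does not increase rank, so we obtain all the bounds except the last.

Before the exit is applied, the $(i,j)$ entry of the value of $[(\cP,\cQ)^\beta]$ is $\sum_lT_{lj}\otimes T'_{il}\otimes1$. The image of this entry lies in the tensor product of the support of $T$, the support of $T'$ and $E_\beta$. By \eqref{eq:support}, the whole matrix has rank at most $s^3\rank T\,\rank T'\,\dim E_\beta$. Multiplying by $s^3/\dim H(\Gamma)$ gives the last bound.
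\qed

\medskip
Choose $\ell\geq1$ with $8^{\ell-1}\geq s^4$, and put $\lambda=3\cdot2^\ell$. A path from $\vin$ to $\vout$ is \emph{deep} if it has a vertex of depth $\ell$, and \emph{shallow} otherwise. Shallow paths have length at most $\lambda-2$.

\begin{lemma}\label{lem:deep}
The deep paths of any network can be partitioned into classes $\cP$, each assigned an integer $\sigma(\cP)\geq1$, so that the paths in $\cP$ have length at most $\lambda\sigma(\cP)$ and
\[
\sum_{\cP}2^{\sigma(\cP)}\rho(\cP)\leq1 .
\]
\end{lemma}

\noindent{\bf Proof.}
We use induction on the construction of the network $\Gamma$. Let $\cP_0$ consist of the deep paths whose greatest depth is exactly $\ell$, and put $\sigma(\cP_0)=1$. These paths have length at most $\lambda$. Cut each of them at its first vertex of depth $\ell$. This writes $[\cP_0]$ as a sum, over the vertices $p$ of depth $\ell$, of operators whose values factor through $\bar k^s\otimes V(p)$. By Lemma \ref{lem:basic}(2),
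\[
\rho(\cP_0)\leq 2s^48^{-\ell}\leq 1/4 .
\]

Every other deep path consists of an entrance of some branch $\beta$, a path from $\vin$ to $\vout$ in each copy of $\Delta_\beta$, and an exit. At least one of the two inner paths is deep in $\Delta_\beta$, and conversely every path of this form is deep and lies outside $\cP_0$. Let $\cS$ be the set of shallow paths of $\Delta_\beta$, and let $\cP,\cQ$ run through its classes of deep paths. We take as classes the sets
\[
(\cP,\cS)^\beta,\qquad(\cS,\cQ)^\beta,\qquad(\cP,\cQ)^\beta,
\]
each preceded by an arbitrary entrance of $\beta$. We assign them the integers
\[
\sigma(\cP)+1,\qquad\sigma(\cQ)+1,\qquad\sigma(\cP)+\sigma(\cQ)+1 .
\]
The bound on lengths is immediate, and the entrances do not increase $\rho$. By Lemma \ref{lem:product} and induction, each of the three families contributes at most $2w_\beta$ to the sum. The total is at most $\frac12+\frac6{16}<1$.
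\qed

\begin{lemma}\label{lem:ascending}
Let $j\geq0$. In any network, the paths from vertices of depth $j$ to $\vout$ can be partitioned into classes $\cP$, each assigned an integer $\sigma(\cP)\geq0$, so that the paths in $\cP$ have a common initial vertex and length at most $\lambda(\sigma(\cP)+1)$, and
\[
\sum_{\cP}2^{\sigma(\cP)}\rho(\cP)\leq 3s^4(3/8)^j .
\]
\end{lemma}

\noindent{\bf Proof.}
For $j=0$, take the path of length zero at $\vout$ as one class and the shallow paths as another, both with $\sigma=0$, and add the classes of Lemma \ref{lem:deep}. The sum is at most $2s^4+1$.

Assume the result for $j$. A vertex of depth $j+1$ lies in a branch $\beta$. Let $\cP$ run through the classes of paths from depth $j$ in $\Delta_\beta$, let $\cQ$ run through its classes of deep paths, and let $\cS$ be its set of shallow paths. The paths starting in the first copy are partitioned by the sets $(\cP,\cS)^\beta$ and $(\cP,\cQ)^\beta$, to which we assign $\sigma(\cP)+1$ and $\sigma(\cP)+\sigma(\cQ)+1$. The remaining paths are partitioned by the sets $\cP^\beta$ for which $\cP$ does not start at $\vin$, and to these we assign $\sigma(\cP)+1$.

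The bound on lengths is again immediate. By Lemmas \ref{lem:product} and \ref{lem:deep}, each of the three families contributes at most $2w_\beta\cdot3s^4(3/8)^j$. Since $6\sum_\beta w_\beta\leq3/8$, the result follows.
\qed

\begin{proposition}\label{prop:small}
There is a constant $C_s$, depending only on $s$, such that the following hold for every network $\Gamma$ and every $j\ge0$, where $p$ runs through the vertices of depth $j$.
\begin{enumerate}
\item The images of the coefficients of all the $G_s(p,\vout)$ span a subspace of $H(\Gamma)$ of dimension at most $C_s(3/8)^j\dim H(\Gamma)$.
\item The common kernel of the coefficients of all the $G_s(\vin,p)$ has codimension at most $C_s(3/8)^j\dim H(\Gamma)$ in $H(\Gamma)$.
\end{enumerate}
\end{proposition}

\noindent{\bf Proof.}
Each $G_s(p,\vout)$ is a sum of some of the $[\cP]$, where $\cP$ runs through the classes of Lemma \ref{lem:ascending}. Fix a class and put $\sigma=\sigma(\cP)$. Then $[\cP]$ is a polynomial of degree at most $\lambda(\sigma+1)$ in $s^3$ variables. The span of its values is therefore spanned by at most
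\[
D(\sigma)=(\lambda(\sigma+1)+1)^{s^3}
\]
values. As $\bar k$ is infinite, this span contains the matrix multiplying each monomial in $\xi$. So the image of every coefficient of $[\cP]$ lies in the sum of the supports of these $D(\sigma)$ values. By \eqref{eq:support}, the images of the coefficients span a space of dimension at most $D(\sigma)\rho(\cP)\dim H(\Gamma)$. Summing over the classes gives (1), with
\[
C_s=3s^4\max_{\sigma\geq0}D(\sigma)2^{-\sigma}<\infty .
\]

For (2), reverse all arrows, dualize all spaces and maps, and keep the labels. After interchanging the two copies and the two factors $H(\Delta_\beta)$ in every branch, we again have a network, with the same depths and the same numbers $w_\beta$. Transposing the generic matrices only permutes $\xi$. Hence the transposes of the coefficients of $G_s(\vin,p)$ are the coefficients of $G_s(p,\vout)$ in the dual network, and (1) applies.
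\qed

\section{Sealed Networks}\label{sec:sealed}

We now use Proposition \ref{prop:small} to impose nilness for all $s$ at once. Fix integers $h_s\geq1$ with
\[
C_s(3/8)^{h_s}\leq2^{-s-2}\qquad(s\geq1).
\]
From here on, $\cN$ is the ideal of Lemma \ref{lem:generic} for the sequence $N_s=6\cdot4^{h_s}$.

\begin{definition}
A network $\Gamma$ is \emph{sealed} if every $\Delta_\beta$ is sealed and
\[
G_s(\vin,p)=0,\qquad G_s(p,\vout)=0
\]
for all $s\geq1$ and all vertices $p$ of depth $h_s$.
\end{definition}

In particular, a network without branches is sealed.

\begin{proposition}\label{prop:trim}
Let $\widehat\Gamma$ be a network in which every $\Delta_\beta$ is sealed and $\sum_\beta w_\beta\leq1/32$. Then there are a subspace $H$ of $\widehat H=H(\widehat\Gamma)$ and a projection $\pi\colon\widehat H\to H$ with the following property. If $\widehat H$ is replaced by $H$ at $\vin$ and $\vout$, the entrances are restricted to $H$, and the exits are composed with $\pi$, then the result is a sealed network.
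\end{proposition}

\noindent{\bf Proof.}
Apply Proposition \ref{prop:small} to $\widehat\Gamma$ with $j=h_s$. Let $O$ be the sum over all $s$ of the subspaces in part (1), and let $I$ be the intersection over all $s$ of the kernels in part (2). Both the dimension of $O$ and the codimension of $I$ are at most
\[
\sum_{s\geq1}2^{-s-2}\dim\widehat H=\tfrac14\dim\widehat H .
\]
Let $H$ be a complement to $I\cap O$ in $I$. Then $\dim H\geq\frac12\dim\widehat H$, and there is a projection $\pi$ onto $H$ which kills $O$. The numbers $w_\beta$ are at most doubled, so the new diagram is a network. For $p$ of positive depth, $G_s(\vin,p)$ has been restricted to $H$ and $G_s(p,\vout)$ has been composed with $\pi$. The new network is therefore sealed.
\qed

\medskip
We call the operation in Proposition \ref{prop:trim} \emph{trimming}.

\begin{proposition}\label{prop:nil}
If $\Gamma$ is sealed, then $\cN$ annihilates the modules defined by $\Gamma$ and by $\Gamma^{(2)}$.
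\end{proposition}

\noindent{\bf Proof.}
Fix $s$ and put $h=h_s$. We claim that $G_s(p,q)$ has no terms of degree $3\cdot4^h$ or more, for all vertices $p,q$ of $\Gamma$. If $p$ and $q$ lie in a common cell, this follows by induction on the construction of $\Gamma$. Assume that they do not.

If $p$ has depth greater than $h$, it lies in a cell within which its depth is exactly $h$. Every path from $p$ to $q$ passes through the vertex $o=\vout$ of that cell. The cell is a sealed network tensored with a vector space, so
\[
G_s(p,q)=G_s(o,q)\,G_s(p,o)=0 .
\]
In the same way, $G_s(p,q)=0$ if $q$ has depth greater than $h$.

Suppose then that $p$ and $q$ have depth at most $h$. A vertex $p'$ of depth $2h+1$ has depth $h$ in a cell all of whose vertices have depth at least $h+1$ in $\Gamma$. This cell does not contain $q$, so $G_s(p',q)=0$ as before. Now group the paths from $p$ to $q$ which reach depth $2h+1$ according to their first vertex $p'$ of that depth. The part of such a path after $p'$ is an arbitrary path from $p'$ to $q$. Each group thus has $G_s(p',q)$ as a factor of its total weight, and contributes zero. The remaining paths have length less than $3\cdot4^h$ by Lemma \ref{lem:basic}(1). This proves the claim.

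In $\Gamma^{(2)}$, each $G_s(p,q)$ is either computed within one copy or is a product of two such sums, one from each copy. It therefore has no terms of degree $N_s$. So $v_s^{N_s}$ acts as zero in both cases.
\qed

\section{A Simple Nil Algebra}\label{sec:simple}

Networks with a single branch suffice for the first theorem.

\medskip
\noindent{\bf Proof of Theorem \ref{thm:simple}.}
Choose distinct letters $a_1,\dots,a_{32}$, $c_1,\dots,c_{32}$ other than $x$. Let $F'$ be the unital subalgebra of $F$ generated by these letters and $x$, and put $F'_+=F'\cap F_+$.

Let $\Gamma_0$ be the network with $H(\Gamma_0)=k$ and no branches. Given a sealed network $\Gamma_n$, put
\[
U=H(\Gamma_n)\otimes H(\Gamma_n),\qquad\widehat H=U^{\oplus32}.
\]
Form a network on $\widehat H$ with the single branch $\Gamma_n^{(2)}$. Its entrances are the $32$ projections $\widehat H\to U$, labelled $c_i$, and its exits are the $32$ inclusions $U\to\widehat H$, labelled $a_i$. Trim it to obtain a sealed network $\Gamma_{n+1}$.

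Put $z=x-\sum_ia_ix^2c_i$. For $n\geq1$, the element $\sum_ia_ix^2c_i$ maps $V(\vin)$ to $V(\vout)$ in $\Gamma_n$ by the restriction of $\pi$ to $H(\Gamma_n)$, which is the identity. So does $x$, and hence $z$ kills $V(\vin)$. The same holds at the vertex $\vin$ of every cell that is a copy of some $\Gamma_m$ with $m\geq1$. At a vertex which is the vertex $\vin$ neither of $\Gamma_n$ nor of a cell, both $x$ and the $c_i$ act as zero. Thus in $\Gamma_n$ the element $z$ kills $V(p)$ for every $p$ of depth less than $n$.

Let $J$ be the set of $f\in F'_+$ such that, for every $w\in F'$, the element $fw$ kills the space $V(\vin)$ of $\Gamma_n$ for all large $n$. This is an ideal of $F'$. It contains $F'\cap\cN$ by Proposition \ref{prop:nil}. It contains $z$, because a word of length $d$ carries $V(\vin)$ to vertices of depth at most $d$. It does not contain $x$. By Lemma \ref{lem:generic}, the algebra $R=F'_+/J$ has the properties in the first assertion.

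Finally, factor out an ideal of $R$ which is maximal among those not containing $x$. In the quotient, the ideal $S$ generated by $x$ lies in every nonzero ideal. Since $x=\sum_i(a_ix)(xc_i)$, we have $S=S^2$. So $S$ is a simple nil algebra by Lemma \ref{lem:heart}.
\qed

\begin{remark}
We have not tried to minimize the number $32$. One summand is not enough, since $x=ax^2c$ gives $x=a^nx(xc)^n$ for all $n$. Also, a simple nil algebra is never finitely generated, by Nakayama's lemma.
\end{remark}

\section{Extension of Scalars}\label{sec:scalars}

The maximal ideal used above gives no control over what happens when the field is enlarged. In this section we avoid it, by building an algebra in which all linear functionals are realized by two-sided multiplications.

\begin{proposition}\label{prop:functionals}
Let $k$ be a countable field. There is a countable stably nil $k$-algebra $R$ with an element $x$, $x^2\neq0$, which has the following property. For every finite dimensional subspace $P\subseteq R$ and every $f\in P^*$ there are finitely many $a_i,c_i\in R$ such that
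\[
\sum_ia_i\,p\,c_i=f(p)\,x\qquad\text{for all }p\in P .
\]
\end{proposition}

The proof needs a fact from linear algebra.

\begin{lemma}\label{lem:linear}
Let $P$ and $U$ be finite dimensional spaces with $\dim P=q$. Let $p\mapsto\bar p$ be a linear map $P\to\End(U)$, and let $0\neq f\in P^*$. Suppose that $\rank\bar p\geq\mu$ whenever $f(p)\neq0$. Then there are a space $Z$ with $\dim Z\geq\mu/(2q^2)$ and linear maps $\gamma_i\colon Z\to U$ and $\alpha_i\colon U\to Z$, for $1\le i\le q$, such that
\[
\sum_i\alpha_i\,\bar p\,\gamma_i=f(p)1_Z\qquad\text{for all }p\in P.
\]
\end{lemma}

\noindent{\bf Proof.}
Among all systems satisfying the displayed equation, including the one with $Z=0$, choose one with $t=\dim Z$ maximal. This is possible because $t\leq q\dim U$. Put
\[
U'=\bigcap_{i,p}\ker(\alpha_i\bar p),\qquad U''=\sum_{i,p}\bar p\gamma_i(Z).
\]
The codimension of $U'$ and the dimension of $U''$ are at most $q^2t$.

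Suppose that $2q^2t<\mu$. If $\bar p(U')\subseteq U''$, then $\rank\bar p<\mu$, so $f(p)=0$. Hence $f$ lies in the span of the functionals $p\mapsto\psi(\bar pe)$, where $e\in U'$ and $\psi\in U^*$ kills $U''$. We can therefore write $f(p)=\sum_{i=1}^q\psi_i(\bar pe_i)$ with $e_i$ and $\psi_i$ of this kind. Extend $\gamma_i$ to $Z\oplus k$ by sending $1$ to $e_i$, and replace $\alpha_i$ by $(\alpha_i,\psi_i)$. The cross terms $\alpha_i\bar pe_i$ and $\psi_i\bar p\gamma_i$ vanish, so we have a larger system, a contradiction.
\qed

\medskip
We now describe the networks, assuming that $k$ is countable. For a network $\Delta$ and $p\in F$, let $p[\Delta]$ be the component of the action of $p$ on $\Delta^{(2)}$ which goes from the left vertex to the right vertex. It is an endomorphism of $H(\Delta)\otimes H(\Delta)$, and $x^2[\Delta]$ is the identity.

A \emph{task} is a triple $(P,f,m)$, where $P\subseteq F_+$ is a finite dimensional subspace, $0\neq f\in P^*$, and $m$ is a positive integer. A \emph{solution} of the task by networks $\Delta_1,\dots,\Delta_d$ consists of nonzero finite dimensional spaces $E_1,\dots,E_d,Z$ and linear maps
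\[
\gamma_i\colon Z\to U,\quad\alpha_i\colon U\to Z\quad(1\le i\leq m),
\qquad U=\bigoplus_jH(\Delta_j)\otimes H(\Delta_j)\otimes E_j,
\]
such that $\dim U\leq m\dim Z$ and
\begin{equation}\label{eq:solution}
\sum_i\alpha_i\Big(\bigoplus_jp[\Delta_j]\otimes1\Big)\gamma_i=f(p)1_Z
\qquad\text{for all }p\in P .
\end{equation}

There are countably many tasks. List them as $(P_g,f_g,m_g)$, $g\geq1$, and put $r_g=2^{g+5}m_g$. Choose, one after another, pairwise disjoint sets of distinct letters
\[
Y_g=\{a_{g,i,t},\ c_{g,i,t}\mid 1\leq i\leq m_g,\ 1\leq t\leq r_g\},
\]
such that $Y_g$ contains neither $x$ nor any letter occurring in $P_g$. For $p\in P_g$ put
\[
z_g(p)=f_g(p)\,x-\sum_{i,t}a_{g,i,t}\,p\,c_{g,i,t}.
\]

Let $\Gamma_0$ be a network without branches, and suppose that sealed networks $\Gamma_0,\dots,\Gamma_{n-1}$ have been built. Say that task $g$ is \emph{installed in $\Gamma_n$} if $g\leq n$ and the task has a solution by some of these networks. For each such $g$, choose a solution in which the least index of a network used is as large as possible, and let $Z_g$ be its space $Z$. Choose a nonzero space $\widehat H$ whose dimension is divisible by all the numbers $r_g\dim Z_g$. For each installed $g$, fix an isomorphism
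\[
\widehat H\cong(Z_g\otimes E'_g)^{\oplus r_g}.
\]

For each network $\Delta_j$ in the solution of task $g$, attach to $\widehat H$ the branch $\Delta_j^{(2)}\otimes E_j\otimes E'_g$. We call it a \emph{$g$-branch}. Its entrance labelled $c_{g,i,t}$ is the $t$th projection followed by the $j$th component of $\gamma_i\otimes1$. Its exit labelled $a_{g,i,t}$ is the $j$th component of $\alpha_i\otimes1$ followed by the $t$th inclusion. The $g$-branches contribute at most $m_g/r_g=2^{-g-5}$ to $\sum w_\beta$, so this sum is at most $1/32$. Let $\Gamma_n$ be the sealed network obtained by trimming.

\begin{lemma}\label{lem:installed}
If task $g$ is installed in $\Gamma_n$ and $p\in P_g$, then $z_g(p)$ kills the space at the vertex $\vin$ of $\Gamma_n$. The same holds for every copy of $\Gamma_n$ inside one of the networks $\Gamma_{n'}$ or its double.
\end{lemma}

\noindent{\bf Proof.}
The letter $c_{g,i,t}$ leads to the left vertices of the $g$-branches. No letter of $Y_g$ occurs in $p$. A path spelling a word of $p$ can therefore neither leave such a branch nor enter another $g$-branch nested in it. Hence the final letter $a_{g,i,t}$ acts as zero unless the path has arrived at the right vertex of the same branch. By \eqref{eq:solution}, $\sum_{i,t}a_{g,i,t}\,p\,c_{g,i,t}$ maps $V(\vin)$ to $V(\vout)$ by $f_g(p)$ times the identity, and trimming preserves this. The element $f_g(p)x$ acts in the same way.
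\qed

\medskip
Call a task \emph{persistent} if for every $n_0$ it has a solution by networks $\Gamma_n$ with $n\geq n_0$. A persistent task $g$ is installed in $\Gamma_n$ for all large $n$, and the least index of a network used in the $g$-branches of $\Gamma_n$ tends to infinity with $n$.

Let $F'$ now denote the unital subalgebra of $F$ generated by $x$ and the sets $Y_g$ of all persistent tasks, and put $F'_+=F'\cap F_+$. For $p\in F'$ define
\[
\rk_n(p)=\frac{\rank p[\Gamma_n]}{(\dim H(\Gamma_n))^2}.
\]
This function is subadditive and is unchanged by nonzero scalar multiples. Put
\begin{align*}
J_0&=\{p\in F'\mid\rk_n(p)\to0\text{ as }n\to\infty\},\\
J&=\{p\in F'_+\mid upw\in J_0\text{ for all words }u,w\in F'\},
\end{align*}
where the empty word is allowed. Then $J_0$ is a subspace and $J$ is an ideal of $F'$.

\begin{lemma}\label{lem:relations}
If task $g$ is persistent and $P_g\subseteq F'_+$, then $z_g(p)\in J$ for all $p\in P_g$.
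\end{lemma}

\noindent{\bf Proof.}
Fix a word $w\in F'$. Consider a path in $\Gamma_n^{(2)}$ which starts at the left vertex and contributes to the action of $w$. If it ends at a vertex which is not the vertex $\vin$ of a copy of some network, then $x$ and the $c_{g,i,t}$ act there as zero, and so does $z_g(p)$.

Otherwise it ends at the vertex $\vin$ of a copy of some $\Gamma_{n'}$. This copy is reached from $\Gamma_n$ by entering a bounded number of nested branches, each belonging to one of the finitely many persistent tasks whose letters occur in $w$. So $n'$ tends to infinity with $n$, uniformly over all such paths. For large $n$, task $g$ is installed in $\Gamma_{n'}$, and Lemma \ref{lem:installed} applies. Thus $(uz_g(p)w)[\Gamma_n]=0$ for every $u$ and all large $n$.
\qed

\begin{lemma}\label{lem:persistent}
Let $P\subseteq F'_+$ be finite dimensional, and let $0\neq f\in P^*$ vanish on $P\cap J_0$. Then $(P,f,m)$ is persistent for some $m$.
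\end{lemma}

\noindent{\bf Proof.}
Put $q=\dim P$ and $\|p\|=\limsup_n\rk_n(p)$. For $\delta>0$ let $P(\delta)$ be the span of those $p\in P$ with $\|p\|<\delta$. Every element of $P(\delta)$ satisfies $\|p\|<q\delta$. As $\delta$ decreases to $0$ these subspaces stabilize, and their limit is therefore $P\cap J_0$. So we can fix $\delta>0$ such that $\|p\|\geq\delta$ for all $p\in P\setminus J_0$.

Put $\varepsilon=\delta/(2q)$, and let $Q_n$ be the span of those $p\in P$ with $\rk_n(p)<\varepsilon$. Every element of $Q_n$ satisfies $\rk_n(p)<\delta/2$. Hence each $p\in P\setminus J_0$ lies outside $Q_n$ for infinitely many $n$. Given $n_0$, we conclude that
\[
\bigcap_{n\geq n_0}Q_n\subseteq P\cap J_0\subseteq\ker f .
\]
This intersection equals $Q_{n_1}\cap\dots\cap Q_{n_d}$ for some $n_1,\dots,n_d\geq n_0$ with $1\leq d\leq q$. If $f(p)\neq0$, it follows that $\rk_{n_j}(p)\geq\varepsilon$ for some $j$.

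Choose the $E_j$ so that the spaces $H(\Gamma_{n_j})\otimes H(\Gamma_{n_j})\otimes E_j$ have equal dimensions. Let $U$ be their direct sum, and put $\bar p=\bigoplus_jp[\Gamma_{n_j}]\otimes1$. Then $\rank\bar p\geq(\varepsilon/q)\dim U$ whenever $f(p)\neq0$. Lemma \ref{lem:linear} gives a solution of $(P,f,m)$ by $\Gamma_{n_1},\dots,\Gamma_{n_d}$ for any integer $m\geq\max\{q,2q^3/\varepsilon\}$, the extra maps being zero. This bound does not depend on $n_0$.
\qed

\medskip
\noindent{\bf Proof of Proposition \ref{prop:functionals}.}
Let $R=F'_+/J$. By Proposition \ref{prop:nil}, $J$ contains $F'\cap\cN$, so $R$ is stably nil. Since $\rk_n(x^2)=1$ for all $n$, we have $x^2\notin J$.

A functional on a finite dimensional subspace of $R$ lifts to a functional $f$ on a finite dimensional subspace $P\subseteq F'_+$, vanishing on $P\cap J$. The subspace $P\cap J$ is the intersection of finitely many subspaces $\{p\in P\mid u_epw_e\in J_0\}$, with $u_e,w_e$ words in $F'$. Hence
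\[
f(p)=\sum_ef'_e(u_epw_e)\qquad(p\in P),
\]
where $f'_e$ is a functional on $u_ePw_e$ which vanishes on $u_ePw_e\cap J_0$. Discard the terms with $f'_e=0$. For each remaining $e$, Lemmas \ref{lem:persistent} and \ref{lem:relations} give a persistent task $g$ such that
\[
\sum_{i,t}a_{g,i,t}\,u_epw_e\,c_{g,i,t}\equiv f'_e(u_epw_e)\,x\pmod J
\qquad(p\in P).
\]
Summing over $e$ completes the proof.
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:stable}.}
The conclusion is preserved by extension of scalars, so we may assume that $k$ is a prime field. Take $R$ and $x$ from Proposition \ref{prop:functionals}, and let $S$ be the ideal generated by $x$. It is stably nil. Taking $P=kx^2$ shows that $x\in S^2$, so $S=S^2\neq0$.

Let $K\supseteq k$ be a field and let $I$ be a nonzero ideal of the $K$-algebra $R\otimes K$. Choose an element $\sum_jp_j\otimes\kappa_j\in I$ with the $p_j$ linearly independent and $\kappa_1\neq0$. Apply Proposition \ref{prop:functionals} to the span of the $p_j$ and the functional taking $p_1$ to $1$ and the other $p_j$ to $0$. We obtain $x\otimes\kappa_1\in I$, and so $S\otimes K\subseteq I$. By Lemma \ref{lem:heart}, $S\otimes K$ is a simple ring.
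\qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor:sji}.}
Let $A=k\oplus S$, with $S$ as in Theorem \ref{thm:stable}. Since $S$ is nil but not nilpotent, it is infinite dimensional. For any field $K\supseteq k$, every element of $A\otimes K$ outside the nil ideal $S\otimes K$ is a unit. Thus $S\otimes K$ is the Jacobson radical of $A\otimes K$ and its only nonzero proper ideal.
\qed

\begin{remark}
Suppose that the characteristic is not $2$. The center of $S$ is zero, since a nonzero central element $z$ would satisfy $zS=S$. By Herstein's theorems \cite[Chapter 1]{He}, a simple ring of characteristic not $2$ with zero center is simple as a Jordan ring, and its commutator subring $[S,S]$ is simple as a Lie ring. So over every field of characteristic not $2$, the complex numbers included, there are a simple nil Jordan algebra and a simple Lie algebra in which every element is ad-nilpotent.
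\end{remark}

Our construction controls nilness only through the finite branches of a network, and we have not been able to make it absorb an arbitrary given nil algebra. We leave this as a question.

\begin{question}
Does every stably nil algebra embed in a simple stably nil algebra?
\end{question}

\end{document}
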